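\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\K}{K}
\newcommand{\can}{\mathrm{can}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\la}{\lambda}

\title{The mod $p$ and $v_1$ algebraic $K$-theory of the $K(1)$-local sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p\geq 7$ be a prime and let $L_{K(1)}S$ be the $K(1)$-local sphere. We compute $V(1)_n\K(L_{K(1)}S)$ for all $n>2p$. Multiplication by $v_2$ is bijective in this range, as conjectured by Ausoni and Rognes. The computation is organized over the space $\Z_p$ of loops of the $p$-adic circle. It uses a linear fiber sequence for the Adams operation, the Brun spectral sequence and the Tate spectral sequence.
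\end{abstract}
\maketitle

\section{Introduction}

Let $p\geq 7$ be a prime. In this paper we determine the mod $p$ and $v_1$ homotopy of the algebraic $K$-theory of the $K(1)$-local sphere $L_{K(1)}S$ in all degrees above $2p$.

Waldhausen proposed to study $\K(S)$ through the chromatic localizations of the sphere \cite{Wal}, see also \cite{Rog}. Ausoni and Rognes computed $V(1)_*\K(\ell)$, where $\ell$ is the $p$-complete connective Adams summand, with the aim of reaching $\K(L_{K(1)}S)$ by Galois descent \cite{AR}. They also conjectured that $v_2$ acts bijectively on $V(1)_*\K(L_{K(1)}S)$ in high degrees \cite{ARred}. Burklund, Hahn, Levy and Schlank showed that the descent fails \cite{BHLS}, so a direct computation is needed.

Let $q=1+p$, let $\Z$ act on $\ell$ by the Adams operation $\psi=\psi^q$, and put $J=\ell^{h\Z}$. Levy reduced the computation of $\K(L_{K(1)}S)$ to that of $\TC(J)$ \cite{Lev}. Lee and Levy computed $V(1)_*\THH(J)$, proved the Segal conjecture for it, and determined $\K(L_{K(1)}S)$ in degrees at most $4p-6$ \cite{LL}. For $k$ sufficiently large, $V(2)_*\TC(\ell^{hp^k\Z})$ is computed in \cite{BHLS}, using that $\psi^{p^k}$ then behaves like the identity. To our knowledge these are the best previous results. The sphere is the case $k=0$, where $\psi$ does not behave like the identity. We obtain (see Theorem \ref{main}):

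\begin{theorem*}
Let $n>2p$. Then
\[ v_2\colon V(1)_n\K(L_{K(1)}S)\to V(1)_{n+2p^2-2}\K(L_{K(1)}S) \]
is bijective. The $\F_p$-vector space $V(1)_n\K(L_{K(1)}S)$ has countably infinite dimension if $n$ is congruent modulo $2p^2-2$ to one of the numbers
\[ -1,0,1,\dots,2p-1 \qquad\text{or}\qquad 2jp-3,\ 2jp-2,\ 2jp-1\quad (2\leq j\leq p-1). \]
It has dimension one if $n\equiv -2$, and it is zero in all other cases.
\end{theorem*}

The infinite groups are built from spaces of locally constant functions on $p\Z_p$. The theorem shows that the Galois descent map, which is not injective by \cite{BHLS}, also fails to be surjective in infinitely many degrees (Corollary \ref{descent}).

The method is the one that H\"oning used for $\THH(\K(\F_q))$ \cite{Hon}. She makes the fiber sequence of $\psi^q-1$ linear over its fiber, deduces a relative smash product, and inserts this into the Brun spectral sequence \cite{Brunss}. In her computation the class $\la_1$ supports a differential when $q$ generates $(\Z/p^2)^*$, but not when $q^{p-1}\equiv 1$ modulo $p^2$. We apply these ideas to the $J$-linear fiber sequence
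\begin{equation}\label{fib}
J\longrightarrow \ell\xrightarrow{\ \psi-1\ }\ell
\end{equation}
(Section \ref{fibsec}). It spreads $\THH(J)$ out over $\Z_p$, and H\"oning's differential reappears at $a\in\Z_p$ as multiplication by $(q^{a(p-1)}-1)/p$.

The Tate spectral sequence of $\THH(J)$ is supported on $p\Z_p$. At each point there are two cases:
\begin{enumerate}
\item the class $\la_1$ is an infinite cycle;
\item there is a differential $d^{2p(p-1)}(\la_1)\doteq \zeta\la_2t^{p^2-p}$.
\end{enumerate}
In both cases all other differentials are forced by the size of the abutment (Section \ref{tatesec}). Case (1) is the pattern found in \cite{BHLS}. Because $(q^{p-1}-1)/p$ is a unit, case (2) occurs near $0$ and on $p\Z_p^\times$. We deduce $V(2)_*\TC(J)$ in Section \ref{tcsec}. In Section \ref{ksec} we show that case (2) on $p\Z_p^\times$ produces two $v_2$-Bocksteins, which account for the groups in degrees congruent to $2p$ and $-2$.

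The idea of simplifying the Tate spectral sequence by working modulo $v_2$ is taken from Hahn, Raksit and Wilson \cite{HRW}. The analysis of $\varphi-\can$ over $\Z_p$ follows \cite{BHLS}.

\section{Notations and recollections}

All spectra are implicitly $p$-completed. We write $P(-)$ and $E(-)$ for polynomial and exterior algebras over $\F_p$, and $\doteq$ for equality up to a unit. The Smith--Toda complexes $V(0)$, $V(1)$ and $V(2)$ are homotopy commutative and associative ring spectra, because $p\geq7$ \cite{Yos}. We use the Bocksteins
\[ Q\colon V(1)\to\Sigma^{2p-1}V(0)\to\Sigma^{2p-1}V(1),\qquad
\beta\colon V(2)\to\Sigma^{2p^2-1}V(1)\to\Sigma^{2p^2-1}V(2). \]
The map $\beta$ is a derivation. Indeed, below degree $2p^2+4p$ the homotopy of $V(2)$ is concentrated in the degrees $0$, $2p-3$, $2p^2-2p-2$, $2p^2-2p-1$, $2p^2-5$ and $2p^2+2p-6$ \cite{Toda}. Comparing with the cells, we see that maps $V(2)\wedge V(2)\to\Sigma^{2p^2-1}V(2)$ are detected in mod $p$ cohomology, where $\beta$ is a Milnor primitive.

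Let $\T$ be the circle group. For a spectrum $Y$ with $\T$-action and $m\in\Z$, let $F^mY=(S^{-m\mathbb{C}}\wedge Y)^{h\T}$. This multiplicative filtration gives the homotopy fixed point and Tate spectral sequences, with $E^2$-terms $V_*Y\otimes P(t)$ and $V_*Y\otimes P(t^{\pm1})$ for a coefficient spectrum $V$. We say that $xt^m$ has \emph{filtration} $m$ and that $d^{2m}$ has \emph{length} $m$. We have $d^2(x)=t\sigma x$, where $\sigma$ is the derivation given by the circle action. For a bounded below cyclotomic spectrum, $\TC$ is the fiber of $\varphi-\can\colon Y^{h\T}\to (Y^{tC_p})^{h\T}\simeq Y^{t\T}$ \cite{NS}.

We use the following results.

\smallskip\noindent\textbf{(R1)} \cite{MS,AR,AHL}. We have $V(1)_*\THH(\ell)=\THH_*(\ell;\F_p)=E(\la_1,\la_2)\otimes P(\mu)$ with $|\la_i|=2p^i-1$ and $|\mu|=2p^2$. The Frobenius inverts $\mu$, the class $v_2$ is detected by $t\mu$, and $\mu$ maps non-trivially to $\THH(\F_p)$. The groups $\pi_{2p-1}\THH(\ell)$ and $\pi_{2p-1}\THH(\ell;\Z_p)$ are $\Z_p\{\la_1\}$, with $\sigma v_1\doteq p\la_1$. The class $\la_1$ lifts to $\pi_{2p-1}\TC(\ell)$ and maps non-trivially to $\THH(\Z_p)$. The $P(v_2)$-module $V(1)_*\TC(\ell)$ is free on
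\[ E(\partial,\la_1,\la_2)\ \oplus\ E(\la_2)\{t^d\la_1\}\ \oplus\ E(\la_1)\{t^{dp}\la_2\},\qquad 0<d<p,\quad |\partial|=-1. \]

\noindent\textbf{(R2)} \cite{BM,Qu}. We have $V(0)_*\THH(\Z_p)=E(\la_1)\otimes P(\mu_1)$ with $|\mu_1|=2p$. The Frobenius inverts $\mu_1$, and $v_1$ is detected by $t\mu_1$. The $P(v_1)$-module $V(0)_*\TC(\Z_p)$ is free, and $\pi_{2p-1}\TC(\Z_p)\cong\Z_p$. The groups $V(1)_n\K(\Z_p)$ and $V(1)_n\K(\F_p)$ vanish for $n\geq 2p$.

\smallskip\noindent\textbf{(R3)} \cite{Lev}. There is a cofiber sequence $\K(J)\to\K(L_{K(1)}S)\to\Sigma\K(\F_p)$. The trace induces an equivalence from the fiber of $\K(J)\to\K(\Z_p)$ to the fiber of $\TC(J)\to\TC(\Z_p^{B\Z})$.

\smallskip\noindent\textbf{(R4)} \cite{LL}. The map $\varphi\colon V(1)_n\THH(J)\to V(1)_n\THH(J)^{tC_p}$ is bijective for $n\gg0$.

\smallskip
Let $C$ be the ring of locally constant functions $\Z_p\to\F_p$, and let $\iota\in C$ be reduction modulo $p$. A $C$-module $N$ has restrictions $N|_U$ to clopen sets and stalks $N(a)$ at points. Both are exact functors of $N$.

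\smallskip\noindent\textbf{(R5)} \cite[Section 3]{BHLS}. Let $W=\THH(S^{B\Z})$. Its mod $p$ homology is $C\otimes E(\zeta)$ with $|\zeta|=-1$, and $\sigma\zeta=\pm\iota$. The Frobenius sends the idempotent of a clopen set $U$ to that of $pU$. The class $\varphi(\zeta)$ lifts to $W^{hC_p}$, with underlying class $\zeta|_{p\Z_p}$. These facts can be read off from the map of $W$ to the cochains on the free loop space of $B\Z$. Its component at $a\in\Z$ is a circle on which $\T$ acts with degree $a$.

\section{The fiber sequence relating $J$ and $\ell$}\label{fibsec}

Put $X=\THH(J)$ and $A=V(1)_*X$. The spectrum $X$ is an algebra over $W$, so all spectral sequences below are $C$-linear. By \eqref{fib} we have $V(1)_*J=E(\zeta)$. For $a\in\Z$ let $\ell_a$ be $\ell$ with the bimodule structure given by $(\mathrm{id},\psi^a)$.

\begin{lem}\label{smash}
We have $V(1)_*(\ell\wedge_J\ell)\cong C$, concentrated in degree zero. Evaluation at $a\in\Z$ is induced by the map $\ell\wedge_J\ell\to\ell_a$.
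\end{lem}
\begin{proof}
Let $N=\pi_*(\F_p\wedge_J\ell)$. The operator $\psi-1$ is locally nilpotent on $N$, because it is zero on $V(0)_*\ell$. By the $J$-linearity of \eqref{fib}, its fiber on $\F_p\wedge_J\ell$ is $\F_p$. So $N$ is concentrated in degree zero, and $\psi-1$ is surjective with kernel $\F_p$. The evaluations give a map from $N$ to the functions $\Z\to\F_p$ that turns $\psi-1$ into the difference operator. It is injective on the kernel of $\psi-1$, hence injective. Its image consists of the functions killed by a power of the difference operator, and these form $C$.
\end{proof}

The ring in the next statement was found by Lee and Levy \cite{LL}. We need the description of its stalks.

\begin{prop}\label{thh}
We have $A\cong C\otimes E(\zeta,\la_1,\la_2)\otimes P(\mu)$. For $a\in\Z$ the map $X\to\THH(\ell;\ell_a)$ induces $A\to A(a)/\zeta$. The map $X\to\THH(\ell)^{h\Z}$ induces $A\to A(0)$.
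\end{prop}
\begin{proof}
The Brun spectral sequence \cite{Brunss} of $\THH(J;\ell)\simeq\THH(\ell;\ell\wedge_J\ell)$ is concentrated on one line by Lemma \ref{smash}. Hence
\[ V(1)_*\THH(J;\ell)=C\otimes E(\la_1,\la_2)\otimes P(\mu), \]
with stalk $V(1)_*\THH(\ell;\ell_a)$ at $a\in\Z$. By \eqref{fib}, $X$ is the fiber of $\psi-1$ on $\THH(J;\ell)$. This operator is $C$-linear and locally nilpotent, and each degree is free of rank at most one over $C$. So it is zero. The long exact sequence, whose boundary map is multiplication by $\zeta$, gives the claims.
\end{proof}

Since $V(1)_*J=E(\zeta)$, there is a unique $\epsilon\in V(2)_{2p^2-1}J$ with $\beta\epsilon=1$. We have $V(2)_*X=A\otimes E(\epsilon)$.

\begin{lem}\label{sigma}
We may take $\mu=\sigma\epsilon$. Then $\sigma\mu=\sigma\la_1=0$, $\sigma\la_2\in C\mu$ and $\sigma\zeta=\pm\iota$. The images of $\epsilon$ and $\mu$ in $\THH(\F_p^{B\Z})=\THH(\F_p)\wedge W$ come from $\THH(\F_p)$.
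\end{lem}
\begin{proof}
We have $V(1)_{2p^2-1}\F_p^{B\Z}=0$, so the image of $\epsilon$ in $V(2)_*\F_p^{B\Z}$ is determined by its Bockstein. It therefore agrees with the image of the analogous class of $V(2)_*\ell$ under $\ell\to\F_p\to\F_p^{B\Z}$. By (R1), the class $\sigma\epsilon\in V(2)_{2p^2}X=C\mu$ is then non-zero at every point. The remaining formulas follow from degrees and (R5).
\end{proof}

The next two lemmas use that $(q^{p-1}-1)/p$ is a unit. The first is our form of the differential on $\la_1$ in \cite{Hon}.

\begin{lem}\label{Qla}
The function $Q\la_1\in A_0=C$ is non-zero exactly on $\Z_p^\times$.
\end{lem}
\begin{proof}
It suffices to evaluate at $a\in\Z$. Let $Y=\THH(\ell;\ell_a)$. The truncation $\ell_a\to\Z_p$ gives an exact sequence
\[ \pi_{2p-1}\THH(\ell;\Z_p)\longrightarrow\Z_p\{v_1\}\longrightarrow\pi_{2p-2}Y\longrightarrow0. \]
The first map sends $\sigma v_1$ to its Hochschild boundary $\pm(\psi^a-1)v_1$. So it sends $\la_1$ to a unit times $p^{-1}(q^{a(p-1)}-1)v_1$, and $\pi_{2p-2}Y\cong\Z_p/a$ is generated by $v_1$. Now $Q\la_1\neq0$ in $V(1)_0Y$ if and only if $v_1=0$ in $V(0)_*Y$. This holds if and only if $p\nmid a$.
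\end{proof}

\begin{lem}\label{adams}
No $\psi$-invariant class in $V(2)_{2p-1}\THH(\ell)^{h\T}$ lifts $\la_1$.
\end{lem}
\begin{proof}
Let $\la\in\pi_{2p-1}\TC(\ell)$ lift $\la_1$, and put $z=\psi\la-\la$. Then $z$ maps to zero in $\TC(\Z_p)$. Its image in $\pi_{2p-1}\THH(\ell)$ is $(q^{p-1}-1)\la_1\doteq p\la_1$.

Suppose that $z=pz'$. Then $z'$ maps to a generator of $\pi_{2p-1}\THH(\ell)$, and hence non-trivially to $\THH(\Z_p)$. But $z'$ maps to zero in the torsion-free group $\pi_{2p-1}\TC(\Z_p)$. So $z$ is non-zero modulo $p$. It is not a multiple of $v_1$ either, since $v_1$ acts injectively on $V(0)_1\TC(\Z_p)\cong V(0)_1\TC(\ell)$. Thus $z\neq0$ in $V(2)_{2p-1}\TC(\ell)$.

By (R1) we have $V(2)_*\THH(\ell)^{t\T}\cong E(\la_1,\la_2)\otimes P(\mu^{\pm1})$, which vanishes in degree $2p$. So $z$ remains non-zero in $V(2)_{2p-1}\THH(\ell)^{h\T}$. Two lifts of $\la_1$ to this group differ by a class detected by a multiple of $t^{p^2-p}\la_2$, and such a class is $\psi$-invariant. So no lift is invariant.
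\end{proof}

\section{Computations with the Tate spectral sequence}\label{tatesec}

Put $H=V(2)_*X^{h\T}$ and $T=V(2)_*X^{t\T}$.

\subsection{The $E^3$-terms and the abutment}
Let $\tilde A=\{x\in A\mid\sigma x\in\mu A\}$. By Lemma \ref{sigma}, the kernel of $\sigma$ on $A\otimes E(\epsilon)$ consists of the classes $x\pm\epsilon\mu^{-1}\sigma x$ with $x\in\tilde A$. We identify it with $\tilde A$. The homology of $\sigma$ is that of $A/\mu$. So the Tate spectral sequence has
\[ E^3=C|_{p\Z_p}\otimes E(\zeta,\la_1,\la_2)\otimes P(t^{\pm1}). \]
The $E^3$-term of the homotopy fixed point spectral sequence is the same in positive filtration, and it is $\tilde A$ in filtration zero. Both spectral sequences collapse at a finite page. Their terms are finitely generated projective $C$-modules in each bidegree, so the pattern of differentials is locally constant. We write $r\colon H\to\tilde A\subset A$ for the edge homomorphism.

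\begin{lem}\label{segal}
There is a ring isomorphism $\Phi\colon A[\mu^{-1}]\to T$ that maps the stalk at $a$ to the stalk at $pa$ and satisfies
\[ \varphi=\Phi\circ r\colon H\to T,\qquad \beta\Phi(x)=\pm\Phi(\mu^{-1}\sigma x). \]
Moreover, $V(2)_nF^m(X^{tC_p})\cong A[\mu^{-1}]_{n+2m}$ for $m\geq0$.
\end{lem}
\begin{proof}
For large $N$ the class $t^{-p^N}$ is an infinite cycle, and it detects a unit of $T$. Hence $V(1)_*X^{tC_p}$ has a unit of degree $2p^N$. By (R4) this unit is the image of a multiple of a power of $\mu$. So $\varphi(\mu)$ is invertible, and (R4) gives $V(1)_*X^{tC_p}\cong A[\mu^{-1}]$.

The operator $\sigma$ is acyclic on $A[\mu^{-1}]\otimes E(\epsilon)$. The $E^3$-term for $F^m(X^{tC_p})$ is therefore $t^m\ker\sigma$. Let $\Phi(x)$ be the class of $T$ whose image in $V(2)_*X^{tC_p}$ is $\varphi(x\pm\epsilon\mu^{-1}\sigma x)$. The formulas follow, and the claim about stalks follows from (R5).
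\end{proof}

In particular, for $b\in p\Z_p$ the stalk $T(b)$ has a basis with eight elements in each period $2p^2$, in the degrees
\begin{equation}\label{count}
0,\quad -1,\quad -1,\quad -2,\quad 2p-1,\quad 2p-2,\quad 2p-2,\quad 2p-3.
\end{equation}

\begin{lem}\label{zeta}
The class $\Phi(\zeta)$ is detected by $\zeta$. In particular, $\zeta$ is an infinite cycle.
\end{lem}
\begin{proof}
The groups $V(2)_nX$ vanish for $n<-1$. So every class of $V(2)_{-1}X^{tC_p}$ has a well-defined leading coefficient in $V(2)_{-1}X=C\zeta$, and likewise for $X^{t\T}$. By (R5) the leading coefficient of $\varphi(\zeta)$ is $\zeta|_{p\Z_p}$. That of $\varphi(\epsilon\mu^{-1})$ is zero, because the image of this class over $\THH(\F_p)\wedge W$ comes from the connective spectrum $\THH(\F_p)$ by Lemma \ref{sigma}.
\end{proof}

\subsection{The differentials}

\begin{prop}\label{diff}
At each point $b\in p\Z_p$ the Tate spectral sequence has differentials
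\[ d^{2p}(t)\doteq\la_1t^{p+1},\qquad d^{2p^2}(t^p)\doteq\la_2t^{p^2+p}, \]
and one of the following holds.
\begin{enumerate}
\item The classes $\zeta,\la_1,\la_2$ are infinite cycles, and $E^\infty=E(\zeta,\la_1,\la_2)\otimes P(t^{\pm p^2})$.
\item The classes $\zeta,\la_2,\zeta\la_1$ are infinite cycles, and there are further differentials
\[ d^{2p(p-1)}(\la_1)\doteq\zeta\la_2t^{p^2-p},\qquad
d^{2p(p+1)}(\zeta t^{jp})\doteq\la_1\la_2t^{(j+p+1)p}\quad(j\not\equiv0,-1 \bmod p). \]
We have
\[ E^\infty=\F_p\{1,\ \zeta,\ \zeta t^{-p},\ \zeta\la_1,\ \la_2,\ \la_1\la_2,\ \la_1\la_2t^p,\ \zeta\la_1\la_2\}\otimes P(t^{\pm p^2}). \]
\end{enumerate}
\end{prop}
\begin{proof}
The $E^3$-term has eight rows, one for each monomial in $\zeta,\la_1,\la_2$. For degree reasons only the following differentials between rows are possible.
\[
\begin{array}{c|l}
\text{length}&\text{rows}\\ \hline
p&1\to\la_1,\quad \zeta\to\zeta\la_1,\quad \la_2\to\la_1\la_2,\quad \zeta\la_2\to\zeta\la_1\la_2\\
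p^2-p&\la_1\to\zeta\la_2\\
p^2-p+1&\zeta\la_1\to\la_2\\
p^2&1\to\la_2,\quad \zeta\to\zeta\la_2,\quad \la_1\to\la_1\la_2,\quad \zeta\la_1\to\zeta\la_1\la_2\\
p^2+p-1&1\to\zeta\la_1\la_2\\
p^2+p&\zeta\to\la_1\la_2
\end{array}
\]
By Lemma \ref{segal}, the units of $T(b)$ lie in degrees divisible by $2p^2$. So $t$ and $t^p$ both support differentials.

Suppose that $d^{2p}(t)=0$. Then $t$ must hit $\la_2t^{p^2+1}$, and $t^p$ must hit $\zeta\la_1\la_2t^{p^2+2p-1}$. The row $\zeta\la_1$ is not hit, since $\zeta$ is an infinite cycle. It supports no differential of length $p^2-p+1$, since this would kill the whole row $\la_2$. We have
\[ d^{2p^2}(\zeta\la_1t^n)=(un+c)\,\zeta\la_1\la_2t^{n+p^2} \]
with constants $u\neq0$ and $c$. The target of $t^p$ is not hit here, so $un+c=0$ for $n\equiv-1\bmod p$. These classes $\zeta\la_1t^n$ survive. They give $p$ classes per period in degrees divisible by $2p$, which contradicts \eqref{count}. Hence $d^{2p}(t)\doteq\la_1t^{p+1}$, and
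\[ E^{2p+1}=E(\zeta,\la_1,\la_2t^n)\otimes P(t^{\pm p}) \]
for some $0\leq n<p$.

The classes $\la_2t^{n+jp}$ are infinite cycles. There are $p$ of them per period, in degrees that agree modulo $2p$, so by \eqref{count} some of them are hit. They can be hit from the row $1$ only if $n=0$, and from the row $\zeta\la_1$ only if $n=1$. If $n=1$, then $\la_1$ has no target in length $p^2-p$. The Leibniz rule then excludes a differential of length $p^2-p+1$. So $n=0$ and $d^{2p^2}(t^p)\doteq\la_2t^{p^2+p}$. All remaining differentials have length divisible by $p$.

Suppose that $d^{2p(p-1)}(\la_1)=0$. Then $E^{2p^2+1}=E(\zeta,\la_1t^{jp},\la_2)\otimes P(t^{\pm p^2})$ for some $j$. This has eight classes per period, so it is $E^\infty$. By \eqref{count} we have $j\equiv0\bmod p$. This is case (1).

Otherwise the rows $\la_1$ and $\zeta\la_2$ cancel. By the Leibniz rule, $d^{2p^2}$ leaves one class per period in each of the rows $\zeta\la_1$ and $\zeta\la_1\la_2$. The latter class survives, so it has degree $2p-3$ modulo $2p^2$. Thus $d^{2p^2}(\zeta\la_1)=0$. Finally, \eqref{count} has three classes in degrees congruent to $-1$ modulo $2p$, and $\la_2$ accounts for one of them. So $\zeta t^{jp}$ survives exactly for $j\equiv0,-1\bmod p$. This is case (2).
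\end{proof}

Let $U_1$ and $U_2$ be the clopen subsets of $p\Z_p$ on which case (1) and case (2) hold. Put $Z=p\Z_p^\times$.

\begin{lem}\label{cases}
The set $U_2$ contains $0$ and $Z$.
\end{lem}
\begin{proof}
By Proposition \ref{thh}, the stalks at $0$ of our spectral sequences are those of $\THH(\ell)^{h\Z}$. In case (1) the class $\la_1$ would lift to $V(2)_*(\THH(\ell)^{h\T})^{h\Z}$. This contradicts Lemma \ref{adams}.

Suppose that $U=U_1\cap Z$ is non-empty, and restrict $X$ to $U$. Then $\Phi(\la_1)$ has filtration zero, so $\varphi(\la_1)$ maps to zero in $V(2)_{2p-1}\Sigma X_{hC_p}$. In this degree $V(1)$-homotopy and $V(2)$-homotopy agree. So $\varphi(\la_1)=\can(x)$ for some $x\in V(1)_{2p-1}X^{hC_p}$. By Lemma \ref{Qla} on $U$, the class $Qx$ maps to zero in $V(1)_0X$. So $\can(Qx)$ has positive filtration in the $C_p$-Tate spectral sequence. By Lemma \ref{Qla} on $p^{-1}U\subset\Z_p^\times$, the class $\can(Qx)=\varphi(Q\la_1)$ is a unit of $C|_U$. Hence $1$ is a boundary and $V(1)_*X^{tC_p}$ vanishes on $U$. This contradicts Lemma \ref{segal}.
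\end{proof}

We will not need to know which case holds at the other points.

\section{The $V(2)$-homotopy of $\TC(J)$}\label{tcsec}

Let $H^+\subset H$ and $T^+\subset T$ be the classes of positive filtration. The map $\can\colon H^+\to T^+$ is surjective, and we denote its kernel by $\Xi$. The map $\varphi$ vanishes on $H^+=\ker r$. Put $\bar H=r(H)\subset A$ and $\bar T=T/T^+$. Then $\varphi-\can$ has the same cokernel as the induced map $\bar H\to\bar T$. Its kernel is an extension of the kernel of that map by $\Xi$.

A class in the homotopy fixed point spectral sequence supports a differential exactly if its image in the Tate spectral sequence does. It is a boundary exactly if its image is hit from non-negative filtration. So $\Xi$ is detected by the classes of positive filtration that are hit from negative filtration, and Proposition \ref{diff} gives the following.

\begin{lem}\label{xi}
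The module $\Xi$ is supported on $p\Z_p$. At a point of $U_1$ it has a basis detected by
\[ E(\zeta,\la_2)\{t^d\la_1\}\ \oplus\ E(\zeta,\la_1)\{t^{dp}\la_2\},\qquad 0<d<p. \]
At a point of $U_2$ the classes $\zeta\la_2t^{p^2-p}$ and $\la_1\la_2t^p$ are to be omitted.

We have $\bar H_n(a)=A_n(a)$, except that $\bar H_n(a)=0$ in the following cases:
\begin{itemize}
\item $a\in\Z_p^\times$ and $n\in\{-1,\ 2p-2,\ 2p^2-2,\ 2p^2+2p-3\}$;
\item $a\in U_2$ and $n=2p-1$.
\end{itemize}
\end{lem}

\begin{lem}\label{bar}
The map $\Phi\colon A_n\to\bar T_n$ is bijective for $n\neq2p^2-2$. The classes $\Phi(\zeta)$ and $\Phi(\zeta\la_1)$ have filtration exactly zero at each point. The module $\bar T_{2p^2-2}$ has rank one on $U_1$ and vanishes on $U_2$.
\end{lem}
\begin{proof}
The ranks are read off from Proposition \ref{diff}. For $n\geq2p-1$ with $n\neq2p^2-2$ we have $T_n^+=0$ and $A_n=A[\mu^{-1}]_n$. The remaining degrees with $A_n\neq0$ are $0$, $-1$ and $2p-2$. The first is clear and the second is Lemma \ref{zeta}.

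For the third, choose at a given point a class $x\in A_{2p^2-1}$ such that $\Phi(x)$ is detected by $\la_2$. Since $\Phi(\zeta\mu)$ has filtration $-p^2$, the class $x$ is not a multiple of $\zeta\mu$. Hence $\Phi(\zeta\la_1)\Phi(x)$ is non-zero. It lies in degree $2p^2+2p-3$, where $T^+$ vanishes. So $\Phi(\zeta\la_1)\notin T^+$, and $T_{2p-2}$ has no classes of negative filtration.
\end{proof}

We write $\delta\colon T_{n+1}\to V(2)_n\TC(J)$ for the boundary map.

\begin{prop}\label{V2}
The vector space $V(2)_n\TC(J)$ has countably infinite dimension for
\[ n=-2,\qquad 0\leq n\leq2p-1,\qquad 2jp-3\leq n\leq 2jp-1\ \ (2\leq j\leq p),\qquad 2p^2\leq n\leq2p^2+2p-4. \]
It has dimension one for $n=-1$, $2p^2+2p-3$ and $2p^2+2p-2$, and it is zero otherwise. Moreover:
\begin{enumerate}
\item[(a)] There are classes $\la_2$ and $\Lambda$ in degrees $2p^2-1$ and $2p^2+2p-2$ whose images in $A/\mu$ are non-zero at every point.
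\item[(b)] For $0\leq n\leq2p-3$ we have $V(2)_{n+2p^2-1}\TC(J)=\la_2\cdot V(2)_n\TC(J)$.
\item[(c)] The map $V(2)_{-2}\TC(J)\to V(2)_{-2}\TC(\ell)^{h\Z}\cong\F_p$ is surjective. Its kernel consists of the classes $\delta(f\Phi(\zeta))$ with $f\in C|_Z$.
\item[(d)] We have $\delta(T_{2p^2-2})=0$ and $V(2)_{2p^2-3}\TC(J)\cong\Xi_{2p^2-3}$.
\end{enumerate}
\end{prop}
\begin{proof}
For $n\neq2p^2-2$ we identify $\bar T_n$ with $A_n$ by Lemma \ref{bar}. The map $\varphi-\can\colon\bar H_n\to\bar T_n$ becomes $1-N$, where $(Nx)(a)=\Phi^{-1}\can(x(pa))$. We extend $N$ to $A_n$ by zero on the stalks where $\bar H_n$ vanishes. The operator $N$ kills $\mu A$. It is locally nilpotent on the sections that vanish at $0$. So $1-N\colon A_n\to A_n$ has the same kernel and cokernel as its stalk at $0$. There are four kinds of degrees.

\emph{Degrees with $\bar H_n=A_n$.} The map $1-N$ is bijective unless $n$ is $0$, $2p^2-1$ or $2p^2+2p-2$. In these three degrees $V(2)_n\TC(\ell)$ is spanned by $1$, $\la_2$ and $\la_1\la_2$, respectively. These classes are $\psi$-invariant, so they lift to $\TC(\ell)^{h\Z}$. Hence the kernel and the cokernel of $1-N$ are one-dimensional.

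Let $x$ span the kernel in one of the last two degrees. Then $x(a)\notin\mu A$ for $a$ near $0$. If $x(pa)\notin\mu A$, then $\can(x(pa))$ has filtration zero. The non-zero classes of $\Phi(\mu A)$ in this degree have filtration $-p^2$ by Lemma \ref{bar}. So $x(a)\notin\mu A$. This proves (a) by induction.

\emph{The degrees $-1$, $2p-2$ and $2p^2+2p-3$.} Here $\bar H_n=A_n|_{p\Z_p}$, and $N$ is bijective from the stalk at $pa$ to the stalk at $a$. A section with $x=Nx$ that vanishes on $\Z_p^\times$ vanishes everywhere. So $1-N$ is injective on $\bar H_n$. Its cokernel is infinite-dimensional, because $\bar H_n$ has infinite codimension in $A_n$. For $n=-1$ the map is $f(a)\mapsto f(a)-f(pa)$. On $C$ its image consists of the functions vanishing at $0$, and it fixes the functions supported on $\Z_p^\times$. This gives (c).

\emph{The degree $2p-1$.} Since $0\in U_2$, the map $1-N$ is bijective on $A_n$. Its restriction to $\bar H_n$ is injective, with cokernel $A_n|_{U_2}$.

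\emph{The degree $2p^2-2$.} Here $\bar H_n=A_n|_{p\Z_p}$, and $\can$ maps $A_n|_{U_1}$ bijectively to $\bar T_n$. The operator $\can^{-1}\varphi$ on $A_n|_{U_1}$ is nilpotent, because $U_1$ avoids a neighborhood of $0$. So $\varphi-\can$ is surjective, with kernel isomorphic to $A_n|_{U_2}$. This gives (d).

Adding $\Xi$ from Lemma \ref{xi} gives the stated dimensions. For $0\leq n\leq 2p-3$, multiplication by $\la_2$ maps $\Xi_n$ onto $\Xi_{n+2p^2-1}$ by (a). It also maps $\bar T_{2p-2}$ onto $\bar T_{2p^2+2p-3}$. This gives (b).
\end{proof}

\section{The $V(1)$-homotopy of $\K(L_{K(1)}S)$}\label{ksec}

\subsection{The $v_2$-Bocksteins}
By Proposition \ref{V2}, the operator $\beta$ on $V(2)_*\TC(J)$ can be non-zero only in the degrees from $2p^2-3$ to $2p^2+2p-2$. The next lemma is the source of the two Bocksteins that affect the answer.

\begin{lem}\label{y}
There is a class $y\in H_{2p-2}|_Z$ such that $\beta y$ is detected by $c\,\zeta t^{p^2-p}$ for a unit $c\in C|_Z$.
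\end{lem}
\begin{proof}
By Lemma \ref{bar} we can choose $y$ with $\can(y)=\Phi(\zeta\la_1)|_Z$. Lemmas \ref{sigma} and \ref{segal} give
\[ \can(\beta y)=\pm\Phi(\iota\la_1\mu^{-1})|_Z. \]
This is non-zero at every point of $Z$, because $\iota$ is invertible on $p^{-1}Z=\Z_p^\times$. By Lemma \ref{cases} we are in case (2). So $H|_Z$ is spanned in degree $2p-1-2p^2$ by a class detected by $\zeta t^{p^2-p}$.
\end{proof}

\begin{lem}\label{top}
We have $\beta\Lambda\neq0$.
\end{lem}
\begin{proof}
We compute in $H|_Z$. The product $y\Lambda$ has degree $2p^2+4p-4$, where $H$ vanishes. Hence $y\cdot\beta\Lambda=-\beta y\cdot\Lambda$. By Lemma \ref{y} and Proposition \ref{V2}(a), the right side has leading term $\zeta\la_1\la_2t^{p^2-p}$, up to a unit. This is non-zero by Lemma \ref{xi}.
\end{proof}

\begin{lem}\label{bottom}
The map $\beta\colon V(2)_{2p^2-3}\TC(J)\to V(2)_{-2}\TC(J)$ has a one-dimensional cokernel and an infinite-dimensional kernel.
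\end{lem}
\begin{proof}
By (R1), the group $V(1)_{2p^2-3}\TC(\ell)$ is spanned by the invariant class $v_2\partial$. So $v_2$ acts injectively on $V(1)_{-2}\TC(\ell)^{h\Z}$. The image of $\beta$ therefore lies in the kernel described in Proposition \ref{V2}(c). We show that $\beta$ maps $\Xi_{2p^2-3}|_Z$ onto this kernel. Both claims then follow, since $\Xi_{2p^2-3}|_{p^2\Z_p}$ is infinite-dimensional.

Let $M$ be the cofiber of $v_2^2$ on $V(1)$. There is a cofiber sequence
\[ \Sigma^{2p^2-2}V(2)\xrightarrow{\ i\ }M\longrightarrow V(2) \]
with boundary map $\beta$. We use the following standard fact about a fiber sequence $Y'\to Y\to Y''$ with boundary map $\delta$. Suppose that $x\in V(2)_nY'$, that $\tilde x\in M_nY$ lifts the image of $x$, and that $\tilde x$ maps to $i(w)\in M_nY''$. Then
\begin{equation}\label{chase}
\beta x\equiv\pm\delta w \quad\text{modulo }\beta\delta\bigl(V(2)_{n+1}Y''\bigr).
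\end{equation}

We have $A_{2m-1}=0$ for $1\leq m<p^2$ with $m\neq p$. So in the Tate spectral sequence with coefficients in $V(1)$, the class $t^p$ supports no differential of length less than $p^2$. Choose $\tau\in V(1)_*(F^{p-p^2}X/F^pX)$ with leading term $t^{p-p^2}$. For $f\in C|_Z$ let
\[ e\in V(2)_{2p^2-2}\bigl(X^{t\T}/F^2X\bigr) \]
be the image of $fy\tau$. Since $\beta\tau=0$, Lemma \ref{y} shows that $\beta e$ comes from $V(2)_{-1}(F^0X/F^2X)$ and has leading term $cf\zeta$. Classes of this group are determined by their leading terms. So $\beta e$ is the image of $cf\Phi(\zeta)\in T$.

Let $\bar x\in V(2)_{2p^2-3}F^2X$ be the boundary of $e$. Then $\beta\bar x=0$, so $\bar x$ lifts to a class $\tilde x\in M_{2p^2-3}F^2X$ supported on $Z$. Since $\can(\bar x)=0$, we have $\can(\tilde x)=i(w)$ for some $w\in T_{-1}|_Z$. We apply \eqref{chase} to $F^2X\to X^{t\T}$. The indeterminacy vanishes, because $T_{2p^2-2}$ has filtration $p$ on $Z$. We get
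\[ w\equiv\pm cf\Phi(\zeta)\quad\text{modulo }T^+. \]

The class $\varphi(\tilde x)$ comes from $M_{2p^2-3}F^2(X^{tC_p})$. This group is zero by Lemma \ref{segal}, because $A[\mu^{-1}]$ vanishes in the degrees $2p^2+1$ and $3$. So $\bar x$ defines a class $x\in V(2)_{2p^2-3}\TC(J)$ that lies in $\Xi|_Z$. We now apply \eqref{chase} to $\varphi-\can$. The indeterminacy vanishes by Proposition \ref{V2}(d), and $\delta(T^+)=0$. Hence $\beta x=\pm\delta(cf\Phi(\zeta))$.
\end{proof}

\begin{lem}\label{middle}
For $0\leq n\leq2p-1$ the cokernel of $\beta\colon V(2)_{n+2p^2-1}\TC(J)\to V(2)_n\TC(J)$ is infinite-dimensional.
\end{lem}
\begin{proof}
For $n\geq2p-2$ the source is one-dimensional. Let $n\leq2p-3$. By Proposition \ref{V2}(b) the image of $\beta$ is $\beta\la_2\cdot V(2)_n\TC(J)$. We have $V(2)_0\TC(J)=\F_p\{1\}\oplus\Xi_0$. Since $v_2\neq0$ in $V(1)_*\TC(\ell)$, the class $\beta\la_2$ lies in $\Xi_0$, which has filtration $p-1$.

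The product of $\beta\la_2$ with a class of $\Xi_n$ lies in $\Xi_n$ and has filtration at least $p$. So it is zero in $H$ by Lemma \ref{xi}. Hence the image of $\beta$ maps to a subspace of $H_n$ of dimension at most one. The image of $V(2)_n\TC(J)$ in $H_n$ contains the infinite-dimensional space $\Xi_n$.
\end{proof}

\subsection{The passage to algebraic $K$-theory}

\begin{lem}\label{ZBZ}
We have $V(1)_n\TC(\Z_p^{B\Z})=0$ for $n\geq2p$.
\end{lem}
\begin{proof}
Let $X'=\THH(\Z_p)\wedge W$, so that $V(0)_*X'=C\otimes E(\zeta,\la_1)\otimes P(\mu_1)$. We argue as in Section \ref{tatesec}, with $V(1)$ in place of $V(2)$. By (R2) the class $\varphi(\mu_1)$ is invertible, so $V(1)_*X'^{t\T}\cong V(0)_*X'^{tC_p}$. As in Lemma \ref{zeta}, the class $\Phi(\zeta)$ is detected by $\zeta$. The Tate spectral sequence is therefore $C|_{p\Z_p}\otimes E(\zeta)$ tensored with that of $\THH(\Z_p)$. It follows that
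\[ E^\infty=C|_{p\Z_p}\otimes E(\zeta,\la_1)\otimes P(t^{\pm p}), \]
and that $\Phi\colon V(0)_*X'[\mu_1^{-1}]\to V(1)_*X'^{t\T}$ is bijective.

In degrees $n\geq2p$ the homotopy fixed point spectral sequence is concentrated in filtration zero, where it is $V(0)_nX'$. The Tate spectral sequence is concentrated in negative filtration. So $\can$ is zero and $\varphi$ is bijective in these degrees.
\end{proof}

\begin{thm}\label{main}
For $n>2p$ there is an isomorphism $V(1)_n\K(L_{K(1)}S)\cong V(1)_n\TC(J)$, compatible with $v_2$, and multiplication by $v_2$ is bijective on these groups. Their dimension is countably infinite if $n$ is congruent modulo $2p^2-2$ to an element of
\[ \{-1,0,\dots,2p-1\}\ \cup\ \{2jp-3,\ 2jp-2,\ 2jp-1\mid 2\leq j\leq p-1\}. \]
It is one if $n\equiv-2$, and zero otherwise.
\end{thm}
\begin{proof}
The isomorphism follows from (R2), (R3) and Lemma \ref{ZBZ}. Write $G_n=V(1)_n\TC(J)$, $\bar G_n=V(2)_n\TC(J)$ and $d=2p^2-2$. We have $G_n=0$ for $n<-2$, since $X$ is $(-1)$-connective. So $G_n=\bar G_n$ for $n<2p^2-4$. The non-zero groups $\bar G_m$ have $m\leq2p^2+2p-2$. The boundary map $\bar G_m\to G_{m-d-1}$ therefore lands in degrees at most $2p-1$, where it agrees with $\beta$. We get exact sequences
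\[ 0\longrightarrow G_{n-d}/\operatorname{im}\beta\xrightarrow{\ v_2\ }G_n\longrightarrow\ker(\beta|\bar G_n)\longrightarrow0. \]
For $n\geq2p^2+2p-2$ the right term vanishes, by Proposition \ref{V2} and Lemma \ref{top}. Hence $v_2\colon G_n\to G_{n+d}$ is bijective for $n\geq2p$.

It remains to find $G_n$ for $2p\leq n<2p+d$. For $n<2p^2-4$ it is given by Proposition \ref{V2}. For $n=2p^2-4$ we have $\bar G_n=0$, so $G_n$ is one-dimensional by Lemma \ref{bottom}. For $n=2p^2-3$ the right term is infinite-dimensional by the same lemma. For $2p^2-2\leq n\leq2p^2+2p-3$ the left term is infinite-dimensional by Lemma \ref{middle}. All these groups are countable.
\end{proof}

\begin{cor}\label{descent}
Let $L=\ell[v_1^{-1}]$. The descent map
\[ V(1)_n\K(L_{K(1)}S)\longrightarrow V(1)_n\K(L)^{h\Z} \]
is not surjective for $n=2p+m(2p^2-2)$ with $m\geq1$.
\end{cor}
\begin{proof}
The source is zero by Theorem \ref{main}. In this degree $V(1)_n\K(L)\cong V(1)_n\TC(\ell)$, by \cite{AR}, the localization sequence $\K(\Z_p)\to\K(\ell)\to\K(L)$ of \cite{BlM}, and (R2). By (R1) this group is spanned by $v_2^{m-1}\la_1\la_2$, which is $\psi$-invariant and so lifts to the target.
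\end{proof}

\begin{rmk}
The range $n\geq2p$ in which $v_2$ acts bijectively on $V(1)_n\TC(J)$ is sharp, since $\beta\Lambda$ is a non-zero $v_2$-torsion class in degree $2p-1$. We have not decided whether $\beta\la_2$ vanishes. This affects only the $v_2$-torsion of $V(1)_*\TC(J)$ in the degrees $0$ and $2p-3$. The degrees $n\leq2p$ excluded from Theorem \ref{main} lie in the range treated in \cite{LL}. Our proof uses the multiplication on $V(2)$, so it does not cover the primes $p\leq5$.
\end{rmk}

\end{document}
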